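\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\covol}{\operatorname{covol}}

\title{Optimal Fourier summation formulas on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\R^2$ be any centrally symmetric convex body. Suppose that $\int f=\sum_{x\in X}\lambda_xf(x)$, with weights $\lambda_x>0$, for every Schwartz function $f$ whose Fourier transform is supported in the interior of $K$. We prove that the lower density of $X$ is at least the critical determinant of $K$. Thus no such formula is sparser than the best Poisson summation formula. When $K$ is strictly convex, lattices are the only stationary formulas that attain the bound.

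It follows that the least redundancy of a tight frame of exponentials on a convex planar domain is the reciprocal of the packing density of the domain. It also follows that a lattice is the stealthiest planar configuration for every convex exclusion region. For the disc this is a conjecture of Torquato, Zhang and Stillinger on the hexagonal lattice, which until now was accessible only through a computer-assisted certificate. Our proof uses no computation.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:\R^d\to\mathbf{C}$ be a Schwartz function. We write $e(t)=e^{2\pi it}$ and
\[
\F(f)(\xi):=\int_{\R^d}f(x)e(\langle x,\xi\rangle)\,dx .
\]
The spectrum of $f$ is the support of $\F^{-1}(f)$. Let $K$ be a convex body with $K=-K$, and let $K^\circ$ be its interior. A lattice $\Lambda$ is admissible for $K$ if $\Lambda\cap K^\circ=\{0\}$. For such a lattice, Poisson summation gives
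\begin{equation}\label{poisson}
\int_{\R^d}f(x)\,dx=\frac{1}{\covol(\Lambda)}\sum_{x\in\Lambda^*}f(x)
\end{equation}
whenever the spectrum of $f$ lies in $K^\circ$. The nodes have density $\covol(\Lambda)$. The least covolume of an admissible lattice is the critical determinant $\Delta(K)$, and the lattices that attain it are called critical. So finding the sparsest formula \eqref{poisson} is the lattice packing problem.

One may ask whether nodes that do not form a lattice can do better. In physics, a configuration that satisfies such a formula with equal weights is called stealthy, and it is a ground state for band-limited pair potentials \cite{Su,TZS}. The expected answer for the disc is the following; see also \cite[Section 1]{CCV}.

\begin{conjecture}[Torquato, Zhang and Stillinger \cite{TZS}]\label{conj}
Among planar configurations of density $1$, the hexagonal lattice is stealthy for the largest disc, whose radius is $(4/3)^{1/4}$.
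\end{conjecture}

Cohen, Cohn and Viazovska \cite{CCV} proved the analogous statement for $E_8$ and the Leech lattice. They use the sharp auxiliary functions for the Cohn--Elkies bound \cite{CE}. In dimensions $8$ and $24$ these functions are determined by the Fourier interpolation formulas of \cite{CKMRV}, which build on \cite{RV}. Sardari \cite{Sa} studied interpolation and summation formulas on the plane. He showed that the corresponding data at the radii of the hexagonal lattice do not determine a radial function.

A sharp planar auxiliary function was recently constructed by OpenAI \cite{OA}, using interval arithmetic. Together with the linear programming argument of \cite{CCV}, it implies Conjecture~\ref{conj}. That construction is radial, so it applies only to ellipses.

For general $K$, Landau's theorem \cite{La} gives the lower bound $2^{-d}|K|$ for the density of the nodes; see \cite{Bj}. Huang \cite{Hu} relates the sharpness of this bound to tiling, through the theorem of Lev and Matolcsi \cite{LM}. To our knowledge, the exact answer in the plane was known only for ellipses and for the bodies that tile, namely parallelograms and hexagons.

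In this paper we find the exact answer for every convex body in the plane. The proof needs no auxiliary function.

\subsection{Summation formulas with a convex gap}
From now on $d=2$. We say that a positive tempered measure $\mu$ on $\R^2$ is a \emph{summation formula with gap $K$} if
\begin{equation}\label{gap}
\int f\,d\mu=\int_{\R^2}f(x)\,dx
\end{equation}
for every Schwartz function $f$ with spectrum in $K^\circ$. Its nodes are the points of $\supp\mu$. The weights need not be equal, and the nodes need not be periodic or separated. Let $B(y,R)$ be the open Euclidean disc with centre $y$ and radius $R$, and let
\[
D^-(X):=\liminf_{R\to\infty}\ \inf_{y\in\R^2}\frac{\#(X\cap B(y,R))}{\pi R^2}
\]
be the lower Beurling density of $X$. We state our main theorem.

\begin{theorem}\label{main}
Let $K\subset\R^2$ be a convex body with $K=-K$. Every summation formula $\mu$ with gap $K$ satisfies
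\[
D^-(\supp\mu)\geq\Delta(K).
\]
Equality holds for the formula \eqref{poisson} of a critical lattice.
\end{theorem}

We prove Theorem~\ref{main} in section~\ref{secmain}. For periodic measures it determines the size of the smallest positive cubature formulas on the two-dimensional torus. The relation between lattice cubature and lattice packing is classical; see \cite{Ku}.

\begin{corollary}\label{cub}
Let $N(R)$ be the least number of nodes in a formula with positive weights that integrates $e(\langle k,x\rangle)$ exactly over $\R^2/\Z^2$ for all $k\in\Z^2\cap RK^\circ$. For $R\geq1$ we have
\[
\Delta(K)R^2\leq N(R)\leq\Delta(K)R^2+O_K(R).
\]
\end{corollary}

\subsection{Interpolation formulas and tight frames}
Let $\Omega\subset\R^2$ be a convex body, not necessarily symmetric. Let $PW_\Omega$ be the space of square integrable functions with spectrum in $\Omega$. Suppose that $X$ is countable, that $\lambda_x>0$, and that
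\begin{equation}\label{tight}
\sum_{x\in X}\lambda_x|f(x)|^2=\|f\|_2^2\qquad\text{for all }f\in PW_\Omega .
\end{equation}
In other words, the exponentials $\sqrt{\lambda_x}\,e(\langle x,\cdot\rangle)$ form a tight frame of $L^2(\Omega)$. Then we have the interpolation formula
\[
f(y)=\sum_{x\in X}\lambda_xf(x)\,\F(1_\Omega)(y-x).
\]
Petersen and Middleton \cite{PM} found the formulas of this kind in which $X$ is a lattice. The ratio $D^-(X)/|\Omega|$ is the redundancy of the formula.

Let $\delta(\Omega)=|\Omega|/\Delta(\Omega-\Omega)$ be the lattice packing density of $\Omega$. By the theorem of Fejes T\'oth \cite{FT} and Rogers \cite{Ro}, it is also the largest density of a packing by translates of $\Omega$.

\begin{theorem}\label{frames}
The least redundancy of a set $X$ that satisfies \eqref{tight} is $1/\delta(\Omega)$. Moreover, for every $r<1/\delta(\Omega)$ there is $\varepsilon>0$ such that
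\begin{equation}\label{neartight}
\|f\|_2^2\leq\sum_{x\in X}\lambda_x|f(x)|^2\leq(1+\varepsilon)\|f\|_2^2\qquad\text{for all }f\in PW_\Omega
\end{equation}
implies $D^-(X)\geq r|\Omega|$.
\end{theorem}

We prove Theorem~\ref{frames} in section~\ref{secframes}. For example, the least redundancy is $2\sqrt3/\pi$ for a disc and $3/2$ for a triangle.

\begin{remark}
An orthogonal basis of exponentials has redundancy $1$. So if $L^2(\Omega)$ has such a basis, then $\delta(\Omega)=1$ and $\Omega$ tiles the plane. This is Fuglede's conjecture for convex planar domains, proved by Iosevich, Katz and Tao \cite{IKT}. Theorem~\ref{frames} is its sharp quantitative form, with tight frames in place of orthogonal bases and packings in place of tilings.
\end{remark}

\subsection{Optimality of the hexagonal lattice}
Next, we describe the case of equality. We use stationary random measures, as in \cite{CCV}. A periodic measure becomes stationary after a uniformly random translation, so periodic formulas are included.

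\begin{theorem}\label{unique}
Suppose that $K$ is strictly convex. Let $\mu$ be a stationary random summation formula with gap $K$ whose expected number of nodes per unit area is $\Delta(K)$. Then almost surely $\mu$ is a translate of the formula \eqref{poisson} of a critical lattice.
\end{theorem}

\begin{corollary}\label{stealth}
Let $\eta$ be a stationary, locally square integrable point process on $\R^2$ of intensity $\rho>0$ whose structure factor vanishes on $K^\circ$. Then $\rho\geq\Delta(K)$. If $K$ is strictly convex and $\rho=\Delta(K)$, then almost surely $\eta$ is a translate of the dual of a critical lattice.
\end{corollary}

We prove both statements in section~\ref{secunique}. The disc of radius $r$ has critical determinant $\frac{\sqrt3}{2}r^2$, and its critical lattices are hexagonal. Hence Corollary~\ref{stealth} contains Conjecture~\ref{conj}, together with uniqueness.

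\begin{remark}
For ellipses the bound also follows from \cite{OA} and \cite{CCV}, and what is new there is the proof. Theorem~\ref{main} is not expected to hold in all dimensions, since \cite{CCV} constructs a configuration in $\R^{20}$ that is stealthier than every known lattice. Our argument uses the positivity of the weights and the geometry of the plane. It says nothing about signed weights, or about the conjecture of \cite{TZS} in dimension $3$.
\end{remark}

\subsubsection{Method of the proof}
We measure distances in the norm whose unit ball is $K$. For $v\in\partial K$, the lens $L=K\cap(K+v)$ is the union of two halves $C_1$ and $C_2$ of diameter $1$.

Consider first a periodic set of points with mutual distances at least $1$. A random translate of $C_i$ contains $n_i\in\{0,1\}$ of the points, so $(1-n_1)(1-n_2)\geq0$. After averaging, the area per point is at least
\begin{equation}\label{bonf}
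|L|-\int H\,d\sigma,\qquad H(k):=|C_1\cap(C_2-k)|,
\end{equation}
where $\sigma$ is the pair correlation measure. This measure gives mass at most $1$ to every open set of diameter at most $1$.

Our main geometric result is Proposition~\ref{lens}. It says that outside $K^\circ$ the function $H$ is dominated by a superposition of indicators of such sets, with total weight exactly $|L|-\Delta(K)$. Hence \eqref{bonf} is at least $\Delta(K)$. This proves the theorem of Fejes T\'oth and Rogers without Voronoi cells, triangulations or Euler's formula.

For a summation formula there is no point set in frequency space that could be triangulated. However, both inequalities above survive. The integers $n_i$ become orthogonal projections on $L^2(\mu)$, and $\sigma$ becomes the diffraction measure of $\mu$. The projections need not commute, but the product of two positive operators still has nonnegative trace. The bound on $\sigma$ becomes Bessel's inequality.

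\section{Lenses in a normed plane}\label{secgeom}

In this section and the next, $K$ is strictly convex. Let $\|\cdot\|$ be the norm with unit ball $K$, and write $\Delta=\Delta(K)$ and $[a,b]=\det(a,b)$. Diameters are taken in this norm.

We order the points of $\partial K$ by their polar angles, lifted to $\R$, so that $a+\pi$ represents $-a$. We write $(a,b)$ for the open counterclockwise arc from $a$ to $b$, and $\overline{(a,b)}$ for its closure. Lemmas~\ref{mono}, \ref{adm} and \ref{half} are classical; see \cite{MSW}. We include their short proofs.

\subsection{Arcs and inscribed hexagons}

\begin{lemma}\label{mono}
Let $z\neq0$. As $x$ moves along either half of $\partial K$ from $z/\|z\|$ to $-z/\|z\|$, the distance $\|x-z\|$ increases strictly.
\end{lemma}

\begin{proof}
Let $x,y\in\partial K$ lie strictly on one side of $\R z$, with $x$ before $y$. Then $x=\alpha z+\beta y$ with $\alpha,\beta>0$. If $\alpha+\beta\geq1$, then $n=x/(\alpha+\beta)$ lies on the segment from $z$ to $y$, and
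\[
\|x-z\|\leq 1-\|n\|+\|n-z\|<\|y-n\|+\|n-z\|=\|y-z\|.
\]
If $\alpha+\beta<1$, then $x=\alpha(z-y)+(\alpha+\beta)y$ gives $1-\alpha-\beta\leq\alpha\|y-z\|$. Hence
\[
\|x-z\|=\|(1-\alpha)(y-z)-(1-\alpha-\beta)y\|<\|y-z\|.
\]
In both cases the inequality is strict because $K$ is strictly convex. The endpoints follow by continuity.
\end{proof}

We use the following consequence, which we call the \emph{maximum principle}. If an arc of $\partial K$ and a point $z$ lie in one closed half-plane bounded by a line through $0$, then the maximum of $\|x-z\|$ over the arc is attained at an endpoint.

Suppose that $0<\|k\|<2$. By Lemma~\ref{mono}, the points of $\partial K$ at distance less than $1$ from $k$ form an open arc $(p(k),q(k))$ around $k/\|k\|$. Its endpoints are the only common points of $\partial K$ and $\partial K+k$. The map $x\mapsto k-x$ interchanges them, so
\begin{equation}\label{pq}
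k=p(k)+q(k),\qquad p(k)<q(k)<p(k)+\pi .
\end{equation}
Conversely, any $p<q<p+\pi$ are the endpoints associated to $k=p+q$.

For $a\in\partial K$ let $a^-:=p(a)$ and $a^+:=q(a)$. The maps $a\mapsto a^\pm$ are continuous and inverse to each other. They have no fixed points, so they preserve the order. By \eqref{pq},
\[
a^-+a^+=a,\qquad a^{++}=a^+-a,\qquad a<a^+<a^{++}<a^{+++}=a+\pi .
\]
For $a\leq b\leq a+\pi$, Lemma~\ref{mono} gives
\begin{equation}\label{sixth}
\|a-b\|\leq1\iff b\leq a^+,\qquad\qquad \|a+b\|\geq1\iff b\leq a^{++},
\end{equation}
and in each equivalence the cases of equality correspond.

By strict convexity, the height $x\mapsto[a,x]$ first increases strictly and then decreases strictly on $\overline{(a,a+\pi)}$. It takes the same value at $a^+$ and $a^{++}$. Therefore
\begin{equation}\label{height}
[a,\cdot]\text{ increases strictly on }\overline{(a,a^+)},\qquad [a,x]>[a,a^+]\text{ for }x\in(a^+,a^{++}).
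\end{equation}

\begin{lemma}\label{adm}
If $p^+\leq q\leq p^{++}$, then $[p,q]\geq\Delta$.
\end{lemma}

\begin{proof}
Let $i,j$ be integers, not both zero. If $|i|\neq|j|$, then $\|ip+jq\|\geq\big||i|-|j|\big|\geq1$. If $|i|=|j|$, then $\|ip+jq\|\geq1$ by \eqref{sixth}. So $\Z p+\Z q$ is admissible.
\end{proof}

The next lemma locates the arc associated to a sum of three boundary points.

\begin{lemma}\label{three}
Let $s,t,q\in\partial K$ satisfy $s\leq t\leq s^+$ and $t<q\leq s^{++}$. Let $z=s+t+q$, and suppose that $\|z\|<2$. Then
\[
t\leq p(z)<q(z)\leq q^- .
\]
\end{lemma}

\begin{proof}
The direction of $z$ lies in $(s,q)$. Write $p'=p(z)$, $q'=q(z)$ and $J=(p',q')$. By \eqref{sixth}, the sum of any two of $s,t,q$ has norm at least $1$. Hence $J$ contains none of these three points, and it lies in $(s,t)$ or in $(t,q)$. In the first case \eqref{height} gives
\[
[s,z]=[s,p']+[s,q']<2[s,t]\leq[s,t]+[s,q]=[s,z],
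\]
which is impossible. So $J\subset(t,q)$.

Next, we show that $q^-\notin J$. Let $b=q^{--}$. Then $b\leq s$ and $z-q^-=t-(b-s)$. If $b=s$, this vector has norm $1$. If $b<s$, the points of $\partial K$ at distance less than $1$ from $b-s$ form the arc $(s-\pi,b)$, which does not contain $t$. In both cases $\|z-q^-\|\geq1$.

So either $J\subset(t,q^-)$, as claimed, or $J\subset(r,q)$ with $r=\max(t,q^-)$. In the second case $q^{--}\leq s\leq t\leq r$, and \eqref{height} with the orientation reversed gives
\[
[z,q]=[p',q]+[q',q]<2[r,q]\leq[s,q]+[t,q]=[z,q].
\]
This is again impossible.
\end{proof}

\subsection{Lenses}
For $a\leq b<a+\pi$, let $S(a,b)$ be twice the area between the arc $(a,b)$ and its chord. The lens $K\cap(K+k)$ is bounded by the arc $\overline{(p(k),q(k))}$ and its image under $x\mapsto k-x$. Hence
\begin{equation}\label{lensarea}
|K\cap(K+k)|=S(p(k),q(k)).
\end{equation}
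For $a\leq b\leq c<a+\pi$, cutting out the triangle $abc$ gives
\begin{equation}\label{add}
S(a,c)=S(a,b)+S(b,c)+[b-a,c-b],\qquad [b-a,c-b]\geq0 .
\end{equation}

\begin{lemma}\label{half}
Suppose that $\|s-t\|=1$. The line through $s$ and $t$ cuts $(K+s)\cap(K+t)$ into two halves of diameter $1$.
\end{lemma}

\begin{proof}
We may assume that $s=0$ and $t=v\in\partial K$. The two halves are symmetric about $v/2$. The half on which $[v,\cdot]\geq0$ is the convex hull of the arcs $A=\overline{(v,v^+)}$ and $A'=v-\overline{(v^-,v)}$. Each arc has diameter $1$ by \eqref{sixth}. Let $y\in A'$. Then $\|y-v\|=1$, and $\|y-v^+\|\leq1$ because $v^+=v-v^-\in A'$. By the maximum principle, $\|x-y\|\leq1$ for all $x\in A$.
\end{proof}

For $a\in\partial K$ we define
\[
T(a):=\{k\in\R^2:\ \|k\|\geq1,\ \|k-a\|<1,\ \|k-a^+\|<1\}.
\]

\begin{lemma}\label{T}
The set $T(a)$ is contained in an open convex set of diameter $1$. Its points have norm less than $2$. If $1\leq\|k\|<2$, then $k\in T(a)$ if and only if $p(k)<a<q(k)^-$.
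\end{lemma}

\begin{proof}
The set $T(a)$ lies in the interior of $(K+a)\cap(K+a^+)$. One half of this lens contains $0$, so it lies in $K$ by Lemma~\ref{half}. The interior of that half and the open chord from $a$ to $a^+$ both lie in $K^\circ$. Hence $T(a)$ lies in the interior of the other half. The second claim is the triangle inequality. The last claim says that both $a$ and $a^+$ lie in $(p(k),q(k))$.
\end{proof}

\section{The lens inequality}\label{seclens}

Fix any $v\in\partial K$, and let
\[
u:=v^+,\qquad w:=v^{++}=u-v,\qquad D:=[v,u]=[v,w]=[u,w].
\]
Let $L=K\cap(K+v)$. Let $C_1$ and $C_2$ be the parts of the interior of $L$ on which $[v,\cdot]<0$ and $[v,\cdot]>0$, respectively, and let
\[
H(k):=|C_1\cap(C_2-k)|.
\]
The function $H$ is continuous and has compact support. It vanishes unless $[v,k]>0$. In particular $H(0)=0$.

We define a positive measure
\[
m:=m_1+(D-\Delta)\delta_u+m_2
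\]
on $\partial K$. Here $m_1$ and $m_2$ are the atomless measures on $(v,u)$ and $(u,w)$ given by
\[
m_1\big((v,a)\big)=S(v,a)\quad(v\leq a\leq u),\qquad
m_2\big((a,w)\big)=S(a^+,-v)\quad(u\leq a\leq w).
\]
We have $D\geq\Delta$ by Lemma~\ref{adm}. Since $v^-=-w$, the identities \eqref{lensarea} and \eqref{add} give
\[
|L|=S(v^-,u)=S(w,-v)+S(v,u)+D .
\]
Therefore
\begin{equation}\label{mass}
m(\partial K)=|L|-\Delta .
\end{equation}

\begin{proposition}\label{lens}
For every $k$ with $\|k\|\geq1$ we have
\begin{equation}\label{dom}
H(k)\leq\int_{\partial K}1_{T(a)}(k)\,dm(a).
\end{equation}
The inequality is strict if $k\in T(u)$ and $\|k\|>1$.
\end{proposition}

\begin{proof}
We have $H(k)\leq|W|$, where
\[
W:=L\cap(L+k)=K\cap(K+v)\cap(K+k)\cap(K+v+k).
\]
If $\|k\|\geq2$, then $|W|=0$. So suppose that $1\leq\|k\|<2$, and write $p=p(k)$ and $q=q(k)$. By \eqref{sixth},
\begin{equation}\label{far}
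q\leq p^{++}.
\end{equation}
By Lemma~\ref{T}, the right hand side of \eqref{dom} is $m((p,q^-))$, where the arc is empty if $q^-\leq p$.

The condition $k\in T(u)$ means that $p<u$ and $q>w$. Together with \eqref{far}, it implies
\begin{equation}\label{order}
v<p<u<w<q<v+\pi ,
\end{equation}
and then $[v,k]>0$. Since $H(k)=0$ when $[v,k]\leq0$, we may assume for both claims that the direction of $k$ lies in $(v,v+\pi)$. There are four cases.

\medskip
\emph{Case 1: $p<u$ and $q>w$.} We first find the boundary of $W$, using \eqref{order}.

The arc $\overline{(p,u)}$ of $\partial K$ lies in $K+v$ and in $K+k$. Its endpoints lie in $K+v+k$, because
\[
\|p-v-k\|=\|v+q\|\leq1,\qquad\|u-v-k\|=\|w-k\|\leq1 .
\]
By the maximum principle the whole arc lies in $K+v+k$, and so it lies in $\partial W$.

The arc $v+\overline{(w,q)}$ of $\partial K+v$ lies in $K$ and in $K+v+k$. Its endpoints lie in $K+k$, because
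\[
\|w-(k-v)\|=\|u-k\|\leq1,\qquad\|q-(k-v)\|=\|v-p\|\leq1 .
\]
By the maximum principle this arc also lies in $\partial W$.

These two arcs run from $p$ to $u=v+w$ and on to $v+q$. The symmetry $x\mapsto v+k-x$ of $W$ maps them to two arcs that run from $v+q$ back to $p$. The four arcs lie on distinct translates of $\partial K$, so any two of them share at most two points. Hence they traverse $\partial W$ once, counterclockwise. Their chords form a parallelogram with sides $u-p$ and $q-w$. We obtain
\[
|W|=S(p,u)+S(w,q)+[u-p,q-w].
\]
On the other hand, by \eqref{add},
\begin{align*}
m((p,q^-))&=S(v,u)-S(v,p)+D-\Delta+S(w,-v)-S(q,-v)\\
&=S(p,u)+S(w,q)+[p-v,u-p]+[q-w,-v-q]+D-\Delta .
\end{align*}
Using $w=u-v$, we have
\begin{align*}
[p-v,u-p]&=[p,w]-D,\\
[q-w,-v-q]&=[u,q]-D,\\
[u-p,q-w]&=[p,w]+[u,q]-D-[p,q].
\end{align*}
This gives the identity
\begin{equation}\label{key}
m((p,q^-))-|W|=[p,q]-\Delta .
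\end{equation}
Since $p^+<w<q\leq p^{++}$, the right hand side is nonnegative by Lemma~\ref{adm}. If $\|k\|>1$, then $q<p^{++}$, and \eqref{height} gives $[p,q]>[p,p^+]\geq\Delta$. This proves the claim about strictness.

\medskip
\emph{Case 2: $p<u$ and $q\leq w$.} Let $z=v+k=v+p+q$. Since $W\subset K\cap(K+z)$, we may assume that $\|z\|<2$. We check the hypotheses of Lemma~\ref{three} for $s=\min(v,p)$ and $t=\max(v,p)$.

We have $t<q$. Also $q\leq s^{++}$, by \eqref{far} and $q\leq w$. If $s=v$, then $t=p<u=s^+$. Suppose that $s=p$. The convex set $K+p$ contains $0$ and $k$, so it contains $k/\|k\|$. Hence $t=v<k/\|k\|\leq p^+=s^+$.

Lemma~\ref{three} now gives
\[
\max(v,p)\leq p(z)<q(z)\leq q^-\leq u .
\]
By \eqref{lensarea} and \eqref{add},
\[
|W|\leq S(p(z),q(z))\leq S(v,q(z))-S(v,p(z))=m_1\big((p(z),q(z))\big)\leq m((p,q^-)).
\]

\medskip
\emph{Case 3: $p\geq u$ and $q>w$.} Reverse the orientation of the plane and replace $v$ by $-v$. This translates $L$, so $|W|$ is unchanged. It interchanges $p$ with $q$ and $u$ with $w$. The set $T(a)$ is now labelled by $a^+$, and under this relabelling $m_1$ and $m_2$ are interchanged. So this case becomes Case 2.

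\medskip
\emph{Case 4: $p\geq u$ and $q\leq w$.} By \eqref{height} we have $[v,k]=[v,p]+[v,q]\geq2D$. Also $|[v,x]|\leq D$ on the arcs that bound $L$, and hence on $L$. Therefore $|W|=0$.
\end{proof}

\section{Density of the nodes}\label{secmain}

Let $\mu$ be a summation formula with gap $K$, and write $\mu_x=\mu(\{x\})$. For a finitely supported function $c$ on the plane, let
\[
\widehat c(k):=\sum_xc_x\,e(\langle x,k\rangle).
\]

\subsection{Two positive matrices}

\begin{lemma}\label{bessel}
We have $\mu(B(y,1))\ll_K1$ for all $y$. Let $C$ be an open set of diameter at most $1$, and let $c$ be supported on finitely many atoms of $\mu$. Then
\begin{equation}\label{sieve}
\int_C|\widehat c(k)|^2\,dk\leq\sum_x\frac{|c_x|^2}{\mu_x}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(C)$ and $g=\F(\varphi)$. The spectrum of $|g|^2$ lies in $C-C\subset K^\circ$, so
\[
\int|g|^2\,d\mu=\|g\|_2^2=\|\varphi\|_2^2 .
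\]
Applying this to the translates of one nonzero $g$ proves the first claim. By the Cauchy--Schwarz inequality,
\[
\Big|\int\varphi\,\widehat c\,\Big|^2=\Big|\sum_xc_xg(x)\Big|^2\leq\|\varphi\|_2^2\sum_x\frac{|c_x|^2}{\mu_x}.
\]
Taking the supremum over $\varphi$ proves \eqref{sieve}.
\end{proof}

\begin{lemma}\label{finite}
Suppose that $K$ is strictly convex, and let $L$ and $H$ be as in section~\ref{seclens}. Let $\chi$ be a real continuous function that is nonzero at only finitely many points of $X=\supp\mu$. Let $c_x=\mu_x\chi(x)$. Then
\begin{align}
\sum_{x\in X}\chi(x)^2&\geq|L|\int\chi^2\,d\mu-\int_{\R^2}H|\widehat c|^2\label{first}\\
&\geq\Delta(K)\int\chi^2\,d\mu-\int_KH|\widehat c|^2 .\label{second}
\end{align}
\end{lemma}

\begin{proof}
The points of $X$ at which $\chi\neq0$ are isolated in $X$, so they are atoms. For $j=1,2$, consider the matrix indexed by these points with entries
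\[
A_j(x,y):=\frac{\delta_{x,y}}{\mu_x}-\int_{C_j}e(\langle x-y,k\rangle)\,dk .
\]
It is positive semidefinite by Lemmas~\ref{half} and~\ref{bessel}. So is the matrix with entries $c_xA_2(x,y)c_y$. The trace of a product of two positive semidefinite matrices is nonnegative. Hence
\begin{align*}
0&\leq\sum_{x,y}c_xc_yA_2(x,y)A_1(y,x)\\
&=\sum_x\frac{c_x^2}{\mu_x^2}-(|C_1|+|C_2|)\sum_x\frac{c_x^2}{\mu_x}+\int_{C_1}\int_{C_2}|\widehat c(k_2-k_1)|^2\,dk_2\,dk_1 .
\end{align*}
This is \eqref{first}. By Proposition~\ref{lens}, Lemma~\ref{T}, \eqref{sieve} and \eqref{mass},
\[
\int_{\|k\|\geq1}H|\widehat c|^2\leq\int_{\partial K}\Big(\int_{T(a)}|\widehat c|^2\Big)dm(a)\leq(|L|-\Delta(K))\int\chi^2\,d\mu .
\]
This gives \eqref{second}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
We prove a version of the theorem that is uniform in $\mu$. Here $K$ is any symmetric convex body.

\begin{proposition}\label{uniform}
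For every $\rho<\Delta(K)$ there is $R_0=R_0(K,\rho)$ with the following property. If $\mu$ is a summation formula with gap $K$, then every open disc of radius $R\geq R_0$ contains at least $\rho\pi R^2$ nodes of $\mu$.
\end{proposition}

\begin{proof}
The critical determinant is monotone under inclusion and homogeneous of degree $2$. So there is a strictly convex symmetric body $K'\subset K^\circ$ with $\Delta(K')>\rho$. Choose $\chi_0\in C_c^\infty(B(0,1))$ with $0\leq\chi_0\leq1$ and
\[
\Delta(K')\int\chi_0^2>\rho\pi .
\]
Translates of $\mu$ also have gap $K$, so it is enough to consider the disc $B(0,R)$. We may assume that it contains finitely many nodes. We apply Lemma~\ref{finite} to $K'$ and $\chi(x)=\chi_0(x/R)$. All error terms below are uniform in $\mu$.

Choose a Schwartz function $\psi$ such that $\F(\psi)=1$ near $0$, and $\F(\psi)$ is supported in a disc $B$ around $0$ with $K'+B\subset K^\circ$. The Fourier transform of $\chi-\chi*\psi$ is
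\[
(1-\F(\psi)(\xi))\,R^2\F(\chi_0)(R\xi).
\]
For every $N$, this function and its derivatives of order at most $4$ have $L^1$ norm $O_N(R^{-N})$. Hence
\[
|\chi(x)-\chi*\psi(x)|\ll_NR^{-N}(1+|x|)^{-4}.
\]
For $k\in K'$, formula \eqref{gap} applies to $(\chi*\psi)(x)e(\langle x,k\rangle)$. With the first claim of Lemma~\ref{bessel}, we obtain
\[
\widehat c(k)=\int\chi(x)e(\langle x,k\rangle)\,d\mu(x)=\F(\chi)(k)+O_N(R^{-N})\qquad(k\in K').
\]
The same argument, for $\chi^2$ and $k=0$, gives $\int\chi^2d\mu=R^2\int\chi_0^2+O(1)$.

The function $H$ is bounded and continuous, and $H(0)=0$. By dominated convergence,
\[
\int_{K'}H|\widehat c|^2\leq R^2\int_{\R^2}H(\xi/R)\,|\F(\chi_0)(\xi)|^2\,d\xi+O(1)=o(R^2).
\]
Now \eqref{second} shows that the number of nodes in $B(0,R)$ is at least
\[
\Delta(K')R^2\int\chi_0^2-o(R^2).
\]
This exceeds $\rho\pi R^2$ for large $R$.
\end{proof}

Theorem~\ref{main} follows by letting $\rho$ tend to $\Delta(K)$.

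\begin{proof}[Proof of Corollary~\ref{cub}]
The periodic extension of a cubature formula is a summation formula with gap $RK$. Its density is its number of nodes. This gives the lower bound.

Let $\Lambda$ be critical for $K$, and let $C>0$. Round the vectors of a basis of $(R+C)\Lambda$, obtained by scaling a fixed basis of $\Lambda$, to the nearest integer vectors. They generate a lattice $A\Lambda\subset\Z^2$ with $A=(R+C)I+O_K(1)$. If $C$ is large in terms of $K$, then $\|Ax\|\geq R\|x\|$ for all $x$. So $A\Lambda$ is admissible for $RK$. Its formula \eqref{poisson} is $\Z^2$-periodic and has $\Delta(K)R^2+O_K(R)$ nodes on the torus.
\end{proof}

\subsection{Proof of Theorem~\ref{frames}}\label{secframes}
Let $K=\Omega-\Omega$, so that $\Delta(K)=|\Omega|/\delta(\Omega)$.

\begin{lemma}\label{parseval}
A positive measure $\mu$ is a summation formula with gap $K$ if and only if
\begin{equation}\label{par}
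\int|\F(\varphi)|^2\,d\mu=\|\varphi\|_2^2\qquad\text{for all }\varphi\in C_c^\infty(\Omega^\circ).
\end{equation}
\end{lemma}

\begin{proof}
The spectrum of $|\F(\varphi)|^2$ lies in $\Omega^\circ-\Omega^\circ=K^\circ$, so \eqref{gap} implies \eqref{par}.

Conversely, \eqref{par} implies as in Lemma~\ref{bessel} that $\mu(B(y,1))$ is bounded, so $\mu$ is tempered. By polarization, the distribution $\F(\mu)-\delta_0$ annihilates the function $k\mapsto\int\varphi(k+b)\psi(b)\,db$ for all $\varphi,\psi\in C_c^\infty(\Omega^\circ)$. Let $\psi$ tend to a point mass at $b\in\Omega^\circ$. It follows that the distribution vanishes on $\Omega^\circ-b$. These open sets cover $K^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{frames}]
Suppose that \eqref{tight} holds, and let $\mu=\sum\lambda_x\delta_x$. The sets $X$ and $\supp\mu$ agree in every open disc in which $X$ is finite. So Lemma~\ref{parseval} and Theorem~\ref{main} give $D^-(X)\geq\Delta(K)$. The formula of a critical lattice satisfies \eqref{par}, and by density it satisfies \eqref{tight}. This proves the first claim.

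For the second claim, choose $\rho$ with $r|\Omega|<\rho<\Delta(K)$, and let $R=R_0(K,\rho)$. We show that if $\varepsilon$ is small, then \eqref{neartight} forces every open disc of radius $R$ to contain at least $\rho\pi R^2$ points of $X$. Averaging over the centre of the disc then gives $D^-(X)\geq\rho$.

Suppose not. After translations, there are measures $\mu_n$ that satisfy \eqref{neartight} with $\varepsilon=1/n$ and have at most $M$ nodes in $B(0,R)$. Here $M$ is the largest integer less than $\rho\pi R^2$. The upper bound in \eqref{neartight} shows that $\mu_n(B(y,1))$ is bounded uniformly in $n$ and $y$. So a subsequence converges to a positive measure $\mu$, both vaguely and as tempered distributions. The limit satisfies \eqref{par} and has at most $M$ nodes in $B(0,R)$. This contradicts Proposition~\ref{uniform}.
\end{proof}

\section{Uniqueness and the conjecture of Torquato et al.}\label{secunique}

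\subsection{Proof of Corollary~\ref{stealth}}
We first show that Theorems~\ref{main} and~\ref{unique} imply Corollary~\ref{stealth}. Suppose that $f$ has spectrum in $K^\circ$. Since the structure factor vanishes on $K^\circ$, the variable $\int f\,d\eta$ has variance zero. So it equals $\rho\int f$ almost surely.

We apply this to a countable dense family of such $f$. Since $\eta$ is almost surely tempered, $\eta/\rho$ is almost surely a summation formula with gap $K$. Its expected number of nodes per unit area is at most $\rho$, and it is at least $\Delta(K)$ by Proposition~\ref{uniform}. So $\rho\geq\Delta(K)$. In the case of equality we apply Theorem~\ref{unique}.

\subsection{The diffraction measure}
Let $K$ and $\mu$ be as in Theorem~\ref{unique}, and let $X=\supp\mu$. This set is almost surely locally finite. By Proposition~\ref{uniform}, almost every ergodic component of $\mu$ has at least $\Delta=\Delta(K)$ nodes per unit area, and hence exactly $\Delta$. So we may assume that $\mu$ is ergodic.

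By \eqref{gap} the mean of $\mu$ is Lebesgue measure, and by Lemma~\ref{bessel} the numbers $\mu(B(y,1))$ are bounded by a constant. Let $\sigma$ be the Fourier transform of the reduced second moment measure of $\mu$; see \cite[Chapter 8]{DV}. It is an even, positive, tempered measure, and
\begin{equation}\label{spec}
\E\Big|\int f\,d\mu\Big|^2=\int|\F(f)|^2\,d\sigma
\end{equation}
for Schwartz functions $f$. By \eqref{gap}, $\sigma=\delta_0$ on $K^\circ$.

For $h\in C_c^\infty(\R^2)$ let $F_h:=\mu*\F(h)$. This is a stationary random function with
\[
\E\,F_h(x)\overline{F_g(x)}=\int h\overline g\,d\sigma .
\]
If $h$ is supported in a fixed compact set, it follows that
\[
\E\int|\partial^\alpha F_h(x)|^2(1+|x|)^{-3}dx\ll_\alpha\int|h|^2d\sigma
\]
for every multi-index $\alpha$. So we can define $F_h$ by continuity for every bounded Borel function $h$ with compact support. Almost surely $F_h$ is smooth, its derivatives have polynomial growth, and its spectrum lies in the closed support of $h$. We write $F_I$ when $h=1_I$.

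For a random function $\Phi$ that is jointly stationary with $\mu$, let
\[
\E_0\Phi:=\E\int g\Phi\,d\mu,\qquad\text{where }g\geq0\text{ and }\int g=1 .
\]
This does not depend on $g$, and $\E_01=1$.

\begin{lemma}\label{palm}
Let $I$ be a Borel subset of an open set $C$ of diameter at most $1$. Then
\[
\E_0|1-F_I|^2=1-\sigma(I).
\]
So $\sigma(I)\leq1$, and if $\sigma(I)=1$, then almost surely $F_I=1$ on $X$.
\end{lemma}

\begin{proof}
Let $h\in C_c^\infty(C)$. By the definition of $\sigma$, we have $\E_0F_h=\int h\,d\sigma$. Take $g$ to be a Schwartz function with sufficiently small spectrum. Then $g|F_h|^2$ has spectrum in $K^\circ$, and \eqref{gap} gives $\E_0|F_h|^2=\int|h|^2d\sigma$. Now let $h\to1_I$ in $L^2(\sigma)$. Both identities pass to the limit, by the Sobolev embedding and the bound on $\mu(B(y,1))$. Expanding the square proves the lemma.
\end{proof}

We call $a\in\partial K$ \emph{good} if $\sigma((a,a^+))=1$ and neither $a$ nor $a^+$ is an atom of $\sigma$.

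\begin{lemma}\label{good}
The good points are dense in $\partial K$.
\end{lemma}

\begin{proof}
Fix $v\in\partial K$. We take expectations in \eqref{first}, with $\chi(x)=\chi_0(x/R)$ as before. By \eqref{spec}, $\E|\widehat c|^2=|\F(\chi)|^2*\sigma$. Dividing by $\int\chi^2$ and letting $R\to\infty$, we obtain $\Delta\geq|L|-\int H\,d\sigma$. Recall that $H(0)=0$ and $\sigma=\delta_0$ on $K^\circ$. By Proposition~\ref{lens}, Lemma~\ref{palm} and \eqref{mass},
\[
|L|-\Delta\leq\int H\,d\sigma\leq\int_{\partial K}\sigma(T(a))\,dm(a)\leq|L|-\Delta .
\]
So equality holds throughout.

By the strictness in Proposition~\ref{lens}, $\sigma$ gives no mass to $T(v^+)\setminus\partial K$. This holds for every $v$. Since $T(a)\cap\partial K=(a,a^+)$, we get $\sigma(T(a))=\sigma((a,a^+))$ for every $a$. Moreover, $\sigma(T(a))=1$ for $m_1$-almost every $a$. The measure $m_1$ has no atoms and is positive on every subarc of $(v,v^+)$. Hence the good points are dense in this arc, and $v$ is arbitrary.
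\end{proof}

\subsection{Proof of Theorem~\ref{unique}}
Let $a<b<a^+$, where $a$ and $b$ are good. Put $I=(a,b)$ and $I^+=(a^+,b^+)$. By Lemma~\ref{palm}, almost surely
\begin{equation}\label{shift}
F_I-F_{I^+}=F_{(a,a^+)}-F_{(b,b^+)}=0\qquad\text{on }X .
\end{equation}

We first show that the restriction of $\sigma$ to $\partial K$ has finite support. Let $U$ be a closed arc, and let $U^+$ be its image under $a\mapsto a^+$. We take $U$ so short that $U$ and $U^+$ are disjoint, lie in one open half of $\partial K$, and have diameter less than $1/3$. By strict convexity and symmetry, no chord of $U$ is parallel to a chord of $U^+$. Hence
\begin{equation}\label{cones}
(U-U)\cap(U^+-U^+)=\{0\}.
\end{equation}

Let $I,J\subset U$ be arcs with good endpoints, and let
\[
f:=F_I\overline{F_J}-F_{I^+}\overline{F_{J^+}} .
\]
This function has spectrum in $\frac13K$, and it vanishes on $X$ by \eqref{shift}. If $g$ is a Schwartz function with spectrum in $\frac17K$, then \eqref{gap} applies to $|fg|^2$ and gives $\int|fg|^2=0$. So $f=0$.

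By \eqref{cones}, the spectrum of $F_I\overline{F_J}$ is therefore contained in $\{0\}$, and this function is a polynomial. A stationary random polynomial is constant in $x$, and by ergodicity it equals its mean. Thus, almost surely,
\[
F_I\overline{F_J}=\sigma(I\cap J)\qquad\text{on }\R^2 .
\]
In particular $|F_I|^2=\sigma(I)$. If $I$ and $J$ are disjoint, it follows that $\sigma(I)\sigma(J)=0$. By Lemma~\ref{good}, the interior of $U$ contains at most one point of the support of $\sigma|_{\partial K}$. So this support is finite. It is not empty, because good points exist.

Let $k\in\partial K$ be an atom of $\sigma$. Choose a short arc $I$ around $k$ with good endpoints, such that $I$ and $I^+$ contain no atoms other than $k$ and possibly $k^+$. Then $F_I=F_{\{k\}}$ and $F_{I^+}=F_{\{k^+\}}$. Each of these functions has constant modulus, and its spectrum has at most one point. So each is a multiple of an exponential, and \eqref{shift} becomes
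\[
\alpha\,e(\langle x,k\rangle)=\beta\,e(\langle x,k^+\rangle)\qquad(x\in X),
\]
where $|\alpha|^2=\sigma(\{k\})>0$ and $|\beta|^2=\sigma(\{k^+\})$. Hence $k^+$ is also an atom, and $e(\langle x,k^+-k\rangle)$ is constant on $X$. The same argument for $k^+$ shows that $e(\langle x,k\rangle)$ is constant on $X$, since $k^{++}-k^+=-k$.

Therefore $X$ lies in a coset of $\Lambda^*$, where $\Lambda=\Z k+\Z k^+$. This lattice is admissible by the proof of Lemma~\ref{adm}. After a translation we have $X\subset\Lambda^*$. Then $\F(\mu)$ is $\Lambda$-periodic and equals $\delta_0$ on $K^\circ$.

The plane is tiled by triangles of diameter $1$ with vertices in $\Lambda$, and every point of such a triangle is within $2/3$ of a vertex. So the translates of $K^\circ$ by $\Lambda$ cover the plane. It follows that $\F(\mu)=\sum_{l\in\Lambda}\delta_l$, and $\mu$ is the formula \eqref{poisson} of $\Lambda$. Its density is $\covol(\Lambda)$, which must equal $\Delta$. So $\Lambda$ is critical, and Theorem~\ref{unique} is proved. \qed

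\end{document}
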